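\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\norm}[1]{\lVert #1\rVert}

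\title{Heat Kernels on Linear Groups and Their Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large time behavior of the heat kernel on every finitely generated linear group, over any field, and hence on every Euclidean complex with such a group underlying it. The on diagonal decay is always one of
\[
t^{-D/2},\qquad \exp\bigl(-t^{\frac d{d+2}}\bigr),\qquad
\exp\bigl(-t^{\frac d{d+2}}(\log t)^{\frac 2{d+2}}\bigr),\qquad e^{-t},
\]
where $D$ and $d$ are integers. We give a formula that selects the case and computes $d$ from the Zariski closure and the eigenvalues. We find the F\o lner function as well. The result covers all finitely generated metabelian groups, and shows that their Krull dimension is a quasi-isometry invariant when they are not virtually nilpotent. The logarithm never appears on a simply connected complex.
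\end{abstract}

\section{Introduction}

Our subject is the way the algebra of a group governs the decay of heat on the spaces where it acts.

Let $X$ be a connected admissible Euclidean complex in the sense of Pivarski \cite{Piv}, and let $h_t(x,y)$ be its heat kernel. Suppose an infinite finitely generated group $G$ acts freely on $X$, by isometries which permute the polytopes, and that $X/G$ is a finite complex. We call $G$ the underlying group. Write $f\approx g$ if $C_1f(C_2t)\le g(t)\le C_3f(C_4t)$ for large $t$, with positive constants $C_i$. Pivarski \cite[Chapter 5]{Piv} proved that
\begin{equation}\label{piv}
\sup_{x\in X}h_t(x,x)\approx p_{2\lceil t\rceil}(e,e),
\end{equation}
where $p_n$ is the transition function of simple random walk on $G$. The same comparison for covers of compact manifolds is due to Pittet and Saloff-Coste \cite{PS1}. As Pivarski points out, this leaves the problem of finding the decay for a given group. We solve that problem for linear groups. In the statement, $\Fol(n)$ is the F\o lner function, the least size of a set in $G$ whose boundary is at most $1/n$ of its volume.

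\begin{theorem}\label{main}
Let $G$ be an infinite finitely generated subgroup of $\GL_m(K)$, where $K$ is any field, or of a finite product of such general linear groups. Let $X$ be a complex with underlying group $G$. Exactly one line of the following table holds. In it, $D$ and $d$ are positive integers.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|l|l|l}
 & G & \sup_x h_t(x,x)\approx p_{2\lceil t\rceil}(e,e)\approx & \Fol(n)\approx\\ \hline
(1)&\text{virtually nilpotent}& t^{-D/2} & n^D\\
(2)&\text{virtually solvable}& \exp\bigl(-t^{d/(d+2)}\bigr) & \exp(n^d)\\
(3)&\text{virtually solvable}& \exp\bigl(-t^{d/(d+2)}(\log t)^{2/(d+2)}\bigr) & \exp(n^d\log n)\\
(4)&\text{nonamenable}& e^{-t} & \infty
\end{array}
\]
In cases (2) and (3) we have $\Fol\approx\exp V$, where $V$ is computed in Definition \ref{VG} and Theorem \ref{final}. Case (3) requires a field of characteristic zero. It does not occur if $G$ is finitely presented, and so it does not occur if $X$ is simply connected.
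\end{theorem}

Roughly, the formula is the following. Put a finite index subgroup in triangular form. Each nontrivial iterated commutator of weight subgroups in its Zariski closure involves certain ratios of eigenvalues. These generate a multiplicative group, of rank $r$ say, and a field, of transcendence degree $d$. The commutator contributes $n^d$ in positive characteristic. In characteristic zero it contributes $n^d\log n$ if $r=d$, and $n^{d+1}$ if $r>d$. The largest contribution is $V$. For metabelian groups this reduces to a statement about Krull dimension (Corollary \ref{metab}).

Lines (1) and (4) are the theorems of Varopoulos \cite{VSC} and Kesten \cite{Kes}. For \emph{discrete} subgroups of $\GL_m(\mathbb R)$ the only other behavior is $\exp(-t^{1/3})$, by work of Varopoulos and Alexopoulos \cite{Ale}; see the survey \cite{SC}. Pittet and Saloff-Coste extended that estimate to solvable groups of finite rank \cite{PS3}. They also showed that the wreath products $(\Z/p)\wr\Z^d$ and $\Z\wr\Z^d$, which are linear, have the decay in lines (2) and (3) \cite{PS2}. Erschler \cite{Er} found the F\o lner functions of wreath products, and Saloff-Coste and Zheng \cite{SZ} placed free metabelian groups in line (3).

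The closest earlier work is that of Jacoboni \cite{Jac}. She proved that a metabelian group of exponential growth has decay $\exp(-t^{1/3})$ exactly when its Krull dimension is one. She also gave the lower bound in line (2) when the derived subgroup is torsion and the Krull dimension is $d$. Erschler and Frisch \cite{EF}, and Erschler, Frisch and Rychnovsky \cite{EFR}, used ratios of eigenvalues and their transcendence degrees to study the Poisson boundary of linear groups. To our knowledge, the list of possible decays was not known even for metabelian groups. Some hypothesis like linearity is needed, since amenable groups in general have a continuum of behaviors \cite{BZ}.

In section two we give two conditions on a group, one for each side of the heat kernel estimate. In section three we count sums of elements in a field; the functions $n^d$ and $n^d\log n$ arise there. In section four we set up the weights of a linear group and define $V$. In section five we verify both conditions with this same $V$. The main step is an interpolation argument, which lets us use elements of the Zariski closure as though they belonged to $G$. In section six we combine the estimates, and then treat metabelian groups and simply connected complexes.

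\section{Setup for Groups}

\begin{notation}
Let $G$ have a finite symmetric generating set $S$. We write $|g|$ for word length, $B(n)$ for the ball of radius $n$ about $e$, and $\Sigma^l$ for the set of products of $l$ elements of a subset $\Sigma$. The notation $G^F$ always means the direct product of $F$ copies of $G$. We set
\[
\Fol(n)=\min\{|\Omega| : 0<|\Omega|<\infty,\ |\Omega S\setminus\Omega|\le|\Omega|/n\}.
\]
Let $Lf(x)=\sum_{s\in S}(f(x)-f(xs))$ and $q_t=e^{-tL}(e,e)$. Positive constants $c,C$ may change from line to line, but never depend on $n$ or $t$.
\end{notation}

We have $q_t\approx p_{2\lceil t\rceil}(e,e)$. Up to $\approx$, both $q_t$ and $\Fol$ are quasi-isometry invariants, so we may pass to subgroups of finite index. For a virtually nilpotent group with growth of degree $D$ they are $t^{-D/2}$ and $n^D$. These facts can be found in \cite{PS0,PS1,VSC}.

\begin{definition}
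A \textbf{gauge} is one of the functions $n^d$ or $n^d\log n$, with $d\ge0$ an integer. We order gauges by growth: $1<\log n<n<n\log n<n^2<\cdots$. For $d\ge1$ the corresponding \textbf{rate} $\Phi_V(t)$ is $t^{d/(d+2)}$ or $t^{d/(d+2)}(\log t)^{2/(d+2)}$, respectively.
\end{definition}

In the rest of this section $V$ is a gauge with $d\ge1$. If $n^2V(n)$ is within a constant factor of $t$, then $V(n)$ and $t/n^2$ are within a constant factor of $\Phi_V(t)$. Note also that $\exp(-c\Phi_V)\approx\exp(-\Phi_V)$ and $\exp(cV)\approx\exp V$ for every $c>0$.

\begin{definition}
$G$ is \textbf{$V$-thin} if there is a homomorphism $\pi:G\to\Z^k$, with kernel $U$, such that for every positive integer $\beta$ we have
\[
\log\bigl|(U\cap B(n))^{n^\beta}\bigr|\le C_\beta V(n)\qquad\text{for all } n\ge2 .
\]
\end{definition}

\begin{definition}
Elements $a_1,\dots,a_N$ of an abelian group are \textbf{dissociated} if their $2^N$ subset sums are distinct. $G$ is \textbf{$V$-rich} if there are $F$ and $C$ such that for all large $n$ the following exist: a subgroup $\Gamma$ of $G^F$, a homomorphism $\varphi$ from $\Gamma$ to an abelian group, and at least $V(n)/C$ elements of $\Gamma$, each of length at most $Cn$ in $G^F$, whose images under $\varphi$ are dissociated.
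\end{definition}

\begin{lemma}\label{perm}
Finite direct products and finitely generated subgroups of $V$-thin groups are $V$-thin. If a quotient of a finitely generated subgroup of some $G^F$ is $V$-rich, then $G$ is $V$-rich.
\end{lemma}
\begin{proof}
The inclusion of a finitely generated subgroup increases length by at most a constant factor, and $V(Cn)\le C'V(n)$. For thinness, take the product or the restriction of the maps $\pi$. For richness, replace $\Gamma$ by its preimage, and lift the given elements by lifting the words that represent them.
\end{proof}

We will use two standard facts about heat kernels.

\begin{lemma}\label{standard}
Let $L_1$ and $L_2$ be the Laplacians of symmetric, finite range, left invariant continuous time random walks on a group.
\begin{enumerate}
\item[(a)] If $f\ne0$ has finite support, then $e^{-L_1}(e,e)\ge|\supp f|^{-1}\exp\bigl(-\langle L_1f,f\rangle/\norm f_2^2\bigr)$.
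\item[(b)] If $L_1\le L_2$ as quadratic forms, then $e^{-L_2}(e,e)\le e^{-L_1}(e,e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take $\norm f_2=1$. The kernel of $e^{-L_1}$ is largest on the diagonal. Jensen's inequality then gives
\[
e^{-\langle L_1f,f\rangle}\le\langle e^{-L_1}f,f\rangle\le e^{-L_1}(e,e)\norm f_1^2\le e^{-L_1}(e,e)\,|\supp f| .
\]
For (b), note that $\tau(A)=A(e,e)$ is a positive trace on bounded left invariant operators. If $A_s=L_1+s(L_2-L_1)$, then $\frac{d}{ds}\tau(e^{-A_s})=-\tau((L_2-L_1)e^{-A_s})\le0$.
\end{proof}

\subsection{Bounding the heat kernel below}

The pairs of sets in the next proof are F\o lner couples in the sense of Coulhon, Grigor'yan and Pittet \cite{CGrP}.

\begin{proposition}\label{below}
If $G$ is $V$-thin, then $q_t\ge\exp(-C\Phi_V(t))$ and $\Fol(n)\le\exp(CV(n))$ for large $t$ and $n$.
\end{proposition}
\begin{proof}
Give $\pi(G)$ the word length coming from $\pi(S)$. Its balls $A_j$ grow polynomially and satisfy $|A_{2j}|\le C|A_j|$. For $a\in\pi(G)$ choose a lift $\sigma(a)$ of the same length. Put $\Sigma=U\cap B(4n)$ and $\Omega(l,j)=\Sigma^l\sigma(A_j)$. Then $|\Omega(l,j)|=|\Sigma^l||A_j|$. If $|a|<2n$ and $s\in S$, then $\sigma(a)s\sigma(a+\pi(s))^{-1}\in\Sigma$. Hence
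\[
\Omega(l,j)B(1)\subset\Omega(l+1,j+1)\qquad\text{for } j<2n .
\]

Fix $\beta$ with $V(n)=o(n^{\beta-1})$. For large $n$, some multiple $l$ of $n$ with $0\le l<n^\beta$ satisfies $|\Sigma^{l+n}|\le2|\Sigma^l|$. Otherwise we would have $|\Sigma^{n^\beta}|\ge2^{n^{\beta-1}}$, which contradicts thinness. Set $\Omega'=\Omega(l,n)$ and $\Omega=\Omega(l+n,2n)$. Then
\[
\Omega'B(n)\subset\Omega,\qquad|\Omega|\le C|\Omega'|,\qquad\log|\Omega|\le CV(n).
\]

One of the sets $\Omega'B(j)$, $0\le j<n$, has at most $|\Omega|/n$ outer boundary points. This gives $\Fol(n/C)\le|\Omega|$. Next, the function $f(x)=\max(0,1-d(x,\Omega')/n)$ is supported in $\Omega$ and has $\langle Lf,f\rangle\le Cn^{-2}\norm f_2^2$. Lemma \ref{standard}(a) gives $q_t\ge\exp(-CV(n)-Ct/n^2)$. We choose $n$ with $n^2V(n)$ comparable to $t$.
\end{proof}

\subsection{Bounding the heat kernel above}

The idea that many independent short elements force large F\o lner sets comes from Erschler \cite{Er} and Erschler and Zheng \cite{EZ}. We combine it with a comparison of Dirichlet forms, as in \cite{PS1}.

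\begin{proposition}\label{above}
If $G$ is $V$-rich, then $q_t\le\exp(-c\Phi_V(t))$ and $\Fol(n)\ge\exp(cV(n))$ for large $t$ and $n$.
\end{proposition}
\begin{proof}
Let $C_0$ be the constant in the definition of richness. Keep exactly $N=\lceil V(n)/C_0\rceil$ of the elements, $\gamma_1,\dots,\gamma_N$. On $G^F$ define
\[
L'f(x)=\sum_{i=1}^N\bigl(2f(x)-f(x\gamma_i)-f(x\gamma_i^{-1})\bigr).
\]
The walk with Laplacian $L'$ started at $e$ stays in $\Gamma$. At time $1$ its image under $\varphi$ is $\sum Z_i\varphi(\gamma_i)$, where the $Z_i$ are independent and each is a difference of two independent Poisson variables of mean one. Let $\eta=\min(P(Z_i=0),P(Z_i=1))>0$. We can generate $Z_i$ by using a fair coin with values $0,1$ with probability $2\eta$, and another law otherwise. Condition on which indices use the coin, and on the remaining $Z_i$. By dissociation, at most one outcome of the coins makes the sum zero. Averaging $2^{-(\text{number of coins})}$ gives
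\begin{equation}\label{smallball}
e^{-L'}(e,e)\le(1-\eta)^N\le e^{-\eta N}.
\end{equation}

Let $L_F$ be the sum of the copies of $L$ in the $F$ coordinates, so that $e^{-tL_F}(e,e)=q_t^F$. Writing each $\gamma_i$ as a word and using the triangle inequality, we find
\[
\langle L'f,f\rangle=\sum_i\norm{f-f(\cdot\,\gamma_i)}_2^2\le2N(C_0n)^2\langle L_Ff,f\rangle .
\]
By Lemma \ref{standard}(b), $q_t^F\le e^{-\eta N}$ whenever $t\ge2C_0^2n^2N$. Taking the largest such $n$ gives the first claim.

Now suppose $|\Omega S\setminus\Omega|\le|\Omega|/n'$, where $n'\ge4C_0n/\eta$. Let $f$ be the indicator of $\Omega\times\dots\times\Omega\subset G^F$. Each generator moves $f$ by at most $2\norm f_1/n'$ in $\ell^1$. As $f$ is an indicator,
\[
\norm{f-f(\cdot\,\gamma_i)}_2^2=\norm{f-f(\cdot\,\gamma_i)}_1\le\tfrac{\eta}{2}\norm f_2^2 .
\]
Lemma \ref{standard}(a) and \eqref{smallball} give $|\Omega|^F\ge e^{\eta N/2}$. This is the second claim.
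\end{proof}

\section{Counting Sums in a Field}

Let $\Lambda$ be a finitely generated subgroup of $K^*$, with a fixed word length. Let $r$ be its torsion free rank. Let $d$ be the transcendence degree, over the prime field, of the field that $\Lambda$ generates. We can choose algebraically independent $x_1,\dots,x_d\in\Lambda$, and so $r\ge d$.

\begin{definition}\label{vL}
The gauge of $\Lambda$ is
\[
v_\Lambda(n)=\begin{cases}
n^d&\text{if }\operatorname{char}K>0,\\
n^d\log n&\text{if }\operatorname{char}K=0\text{ and }r=d,\\
n^{d+1}&\text{if }\operatorname{char}K=0\text{ and }r>d.
\end{cases}
\]
\end{definition}

Note that $v_\Lambda$ does not change if we pass to a subgroup of finite index, and does not decrease if we enlarge $\Lambda$. If $\Lambda$ is infinite, then $v_\Lambda\ge n$.

\begin{lemma}\label{fewsums}
Fix a positive integer $b$. For $n\ge2$, the number of elements of $K$ which are sums of at most $n^b$ terms $\pm\lambda$, with $\lambda\in\Lambda$ and $|\lambda|\le bn$, is at most $\exp(Cv_\Lambda(n))$.
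\end{lemma}
\begin{proof}
There are at most $Cn^r$ such $\lambda$, and each has a coefficient between $-n^b$ and $n^b$. This settles the second case of Definition \ref{vL}.

In the other cases let $R$ be $\Z[x_1,\dots,x_d]$ or $\Fp[x_1,\dots,x_d]$, according to the characteristic. The field generated by $\Lambda$ is a finite extension of the fraction field of $R$, so it embeds in a matrix ring over that fraction field. Choose $0\ne q\in R$ which clears the denominators in the matrices of the generators of $\Lambda$ and their inverses. If $y$ is one of our sums, then $q^{bn}y$ is a matrix of polynomials of degree at most $Cn$. It is determined by at most $Cn^d$ coefficients. In characteristic $p$ each has $p$ possible values. In characteristic zero each is an integer of size at most $e^{Cn}$, since the sum of the absolute values of all coefficients is a submultiplicative norm.
\end{proof}

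For the reverse bound we use the Mahler measure $m(P)$, the average of $\log|P|$ over the unit torus. If $P(X,Y)$ has leading coefficient $P_*(X)$ as a polynomial in its last variable $Y$, Jensen's formula says
\begin{equation}\label{jensen}
m(P)=m(P_*)+\int\sum_{y:\,P(x,y)=0}\log^+|y|\,dx ,
\end{equation}
with roots counted with multiplicity. In particular $m(P)\ge0$ for nonzero integer polynomials. Boyd \cite{Boyd} and Smyth \cite{Smyth} proved that an integer polynomial with $m(P)=0$ is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at nonconstant Laurent monomials.

The next lemma is an elementary form of the link between Mahler measure and entropy found by Lind, Schmidt and Ward \cite{LSW}. A closely related independence property is proved in \cite{EFR}.

\begin{lemma}\label{mahler}
Let $P\in\Z[X_1,\dots,X_s]$ have $m(P)>0$. For large $n$, the polynomials with coefficients in $\{0,1\}$ and degree less than $n$ in each variable lie in at least $\exp(cn^s)$ classes modulo $P$.
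\end{lemma}
\begin{proof}
We use induction on $s$. If $s=0$, then $P$ is an integer with $|P|\ge2$, and $0$ and $1$ are in different classes. For $s\ge1$ write $X=(X_1,\dots,X_{s-1})$ and $Y=X_s$.

Suppose first that $m(P_*)>0$. By induction there is a set $\mathcal D$ of at least $\exp(cn^{s-1})$ polynomials in $X$, of the allowed form, which are distinct modulo $P_*$. The leading coefficient in $Y$ of a nonzero multiple of $P$ is a multiple of $P_*$. So the sums $\sum_{j<n}k_j(X)Y^j$ with $k_j\in\mathcal D$ are distinct modulo $P$.

Suppose instead that $m(P_*)=0$. By \eqref{jensen} and continuity of roots, there are $\rho>1$, an integer $q\ge1$, and a cube $Q$ of side $1/q$ in the torus $(\mathbb R/\Z)^{s-1}$, such that $P(x,\cdot)$ has a root of modulus at least $\rho$ for each $x\in Q$. (When $s=1$ the torus is a point.) Let $N=\lfloor n/q\rfloor^{s-1}$. The $N$ monomials $X^{qa}$, $0\le a_i<\lfloor n/q\rfloor$, are orthonormal for normalized measure on $Q$. Among their subset sums, choose a maximal set $\mathcal D$ in which any two differ in more than $N/4$ coefficients. A Hamming ball of radius $N/4$ has at most $2^Ne^{-N/8}$ points, so $|\mathcal D|\ge e^{N/8}$.

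Fix $M$ with $\rho^M>3$. We claim that the sums $\sum_{j<\lfloor n/M\rfloor}k_j(X)Y^{Mj}$ with $k_j\in\mathcal D$ are distinct modulo $P$. If not, $P$ divides a difference $\sum_{j\le J}g_j(X)Y^{Mj}$ with $g_J\ne0$. Evaluating at the large root gives
\[
|g_J(x)|\le\sum_{i=1}^J\rho^{-Mi}|g_{J-i}(x)|\qquad\text{for }x\in Q .
\]
Taking norms in $L^2(Q)$, we get $\sqrt N/2\le\sqrt N/(\rho^M-1)$, which is false. So there are at least $\exp(N\lfloor n/M\rfloor/8)$ classes.
\end{proof}

\begin{lemma}\label{extract}
For each $c>0$ there is $\delta>0$ such that any $N$ elements of an abelian group with at least $e^{cN}$ different subset sums include at least $\delta N$ dissociated elements.
\end{lemma}
\begin{proof}
Call the elements $a_1,\dots,a_N$. Order the vectors $x\in\Z_{\ge0}^N$ by their degree $\sum x_i$, and then lexicographically. Call $x$ minimal if it is the first vector with its value of $\sum x_ia_i$. The order respects addition. So if $x$ is minimal and $0\le y\le x$ in each coordinate, then $y$ is minimal.

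There are at least $e^{cN}$ minimal vectors of degree at most $N$. The number of vectors of degree at most $N$ with exactly $j$ nonzero coordinates is $\binom Nj^2$. For small enough $\delta$ we have $\sum_{j\le\delta N}\binom Nj^2<e^{cN}$ for all $N\ge 1$. So some minimal vector has a support $T$ with $|T|>\delta N$. The indicators of all subsets of $T$ are minimal, and therefore give different sums.
\end{proof}

\begin{proposition}\label{manysums}
Let $\Lambda$ be infinite. For large $n$ there are at least $cv_\Lambda(n)$ dissociated elements of $K$ of the form $b\lambda$, where $\lambda\in\Lambda$, $|\lambda|\le Cn$, and $b$ is an integer with $1\le b\le n$. In positive characteristic we can take $b=1$.
\end{proposition}
\begin{proof}
The monomials $x^a$ with $0\le a_i<n$ are linearly independent over the prime field. This settles positive characteristic. In characteristic zero the elements $2^jx^a$ with $1\le2^j\le n$ are dissociated. This settles the case $r=d$.

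If $r>d$, choose $y\in\Lambda$ so that $x_1,\dots,x_d,y$ are multiplicatively independent. By Gauss's lemma, the integer polynomials vanishing at $(x_1,\dots,x_d,y)$ are the multiples of a single nonzero polynomial $P$. If $m(P)$ were zero, the theorem of Boyd and Smyth would make some nonconstant Laurent monomial in $x_1,\dots,x_d,y$ a root of unity. So $m(P)>0$. By Lemma \ref{mahler}, the $n^{d+1}$ monomials $x^ay^j$ with exponents in $[0,n)$ have at least $\exp(cn^{d+1})$ subset sums. Now apply Lemma \ref{extract}.
\end{proof}

\section{Setup for Linear Groups}

We may take $K$ algebraically closed. Let $G\subset\GL_m(K)$ be finitely generated and amenable. By the Tits alternative \cite{Tits}, $G$ is virtually solvable. After passing to a subgroup of finite index, its Zariski closure $\bG$ is connected and solvable. Then $\bG=\bU\rtimes\bT$ with $\bT$ a torus, and in a suitable basis $\bT$ is diagonal and $\bU$ is upper unitriangular \cite[\S10]{Borel}. Let $\pi:\bG\to\bT$ take a matrix to its diagonal part. After passing to finite index again, $\pi(G)$ is free abelian.

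We call $G$ \textbf{prepared} once these steps have been taken. A subgroup of finite index in a prepared group is prepared, and has the same closure. In this section and the next, $G$ is prepared. We view characters of $\bT$ as characters of $G$ through $\pi$. If $\chi$ is nontrivial, then $\chi(\bT)=K^*$, and so $\chi(G)$ is infinite by density.

\begin{definition}
The \textbf{weight} of a position $(i,j)$, $i<j$, is the character $t\mapsto t_{ii}/t_{jj}$ of $\bT$. The character group is free abelian, so each nontrivial weight is a positive power of a unique primitive character. Let $\mathcal R$ be the finite set of these primitive characters.

For $\chi\in\mathcal R$, let $\bU_\chi$ consist of those $u\in\bU$ for which $u-1$ is supported on positions of weight $\chi^\mu$, $\mu\ge1$. Let $\bU_0$ consist of those $u\in\bU$ for which $u-1$ is supported on positions of trivial weight.
\end{definition}

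Weights multiply when matrices do. So these sets are subgroups, $\bU_0$ commutes with $\bT$, and $\bC=\bT\times\bU_0$ normalizes each $\bU_\chi$.

We need one fact about algebraic groups \cite[Proposition 3.3.6 and Theorem 3.3.11]{CGP}. Let a torus act on a connected unipotent group. For each semigroup $A$ of characters there is a unique connected stable subgroup whose Lie algebra is the sum of the weight spaces with weight in $A$. It contains every connected stable subgroup whose weights lie in $A$. The whole group is the product of these subgroups as $A$ runs over the trivial semigroup and the open rays through the nontrivial weights. For the full unitriangular group, these subgroups are given by the support conditions above. It follows that $\bU$ is generated by $\bU_0$ and the $\bU_\chi$. Thus each $g\in\bG$ can be written
\begin{equation}\label{decomp}
g=u_1\cdots u_l\,\pi(g)z,\qquad u_i\in\bigcup_{\chi\in\mathcal R}\bU_\chi,\quad z\in\bU_0 .
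\end{equation}

Write $[x,y]=x^{-1}y^{-1}xy$. A \textbf{bracket} $w(x_1,\dots,x_l)$ is a formal iterated commutator, with any arrangement of parentheses, in which each variable appears once. A single variable counts as a bracket. A bracket equals $1$ when one of its arguments does. On $\bU$ it equals $1$ whenever $l\ge m$.

\begin{definition}\label{VG}
A nonempty set $J\subset\mathcal R$ is \textbf{linked} if $w(u_1,\dots,u_l)\ne1$ for some bracket $w$ and some $u_i\in\bU_{\chi_i}$ with $\{\chi_1,\dots,\chi_l\}=J$. The $\chi_i$ may repeat. Let $\Lambda_J\subset K^*$ be generated by the groups $\chi(G)$, $\chi\in J$. The \textbf{gauge of $G$} is
\[
V_G=\max\{v_{\Lambda_J}:J\text{ is linked}\}.
\]
If no set is linked, we put $V_G=\log n$.
\end{definition}

If no set is linked, then every $\bU_\chi$ is trivial, and $\bG=\bC$ is nilpotent. Otherwise $V_G\ge n$.

\begin{example}\label{affine}
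Let $\Lambda$ be infinite and torsion free, and let $G$ be the group of affine maps generated by $x\mapsto x+1$ and $x\mapsto\lambda x$, $\lambda\in\Lambda$. There is one weight, and $V_G=v_\Lambda$. Taking $\Lambda$ generated by $d$ independent variables gives $(\Z/p)\wr\Z^d$ and $\Z\wr\Z^d$, with gauges $n^d$ and $n^d\log n$. So every entry in lines (2) and (3) of Theorem \ref{main} occurs. Taking $\Lambda=\langle2\rangle\subset\mathbb Q^*$ gives a Baumslag--Solitar group, with gauge $n$. Taking $\Lambda=\langle x,1+x\rangle\subset\mathbb Q(x)^*$ gives Baumslag's finitely presented metabelian group. Here $r=2$ and $d=1$, so the gauge is $n^2$ and the heat kernel decays like $\exp(-t^{1/2})$.
\end{example}

\begin{example}
Let $G\subset\GL_3(\mathbb Q(x))$ be generated by $\operatorname{diag}(2x,2,1)$ and the elementary matrices $1+E_{12}$ and $1+E_{23}$. The three weights have images $\langle x\rangle$, $\langle2\rangle$ and $\langle2x\rangle$. None of them has gauge larger than $n\log n$. However, the first two are linked, and together they generate $\langle x,2\rangle$. So $V_G=n^2$. The decay cannot be read from the weights one at a time.
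\end{example}

\section{Comparing $G$ with Its Eigenvalues}

\subsection{Bounding the number of products}

\begin{proposition}\label{thin}
A prepared group is $V$-thin for every gauge $V\ge\max(V_G,n)$.
\end{proposition}
\begin{proof}
We use the map $\pi$ above, whose kernel is $U=G\cap\bU$. We will sort a long product into a bounded number of blocks, so that each block involves the eigenvalues from only one linked set.

Write each $s\in S$ in the form \eqref{decomp}, with last factor $z_s$. Let $Y$ be the finite set of factors $u_i$ that appear, each labelled by a $\chi$ with $u_i\in\bU_\chi$. Let $\Xi\subset K$ consist of $1$ and all entries of the $z_s$ and of the elements of $Y$.

Fix $n\ge2$. Call a unitriangular matrix \emph{$(\Lambda,b)$-small} if each entry above the diagonal is a sum of at most $n^b$ terms $\pm\kappa\lambda$, where $\kappa$ is a product of $b$ elements of $\Xi$, $\lambda\in\Lambda$, and $|\lambda|\le bn$. Grouping terms by $\kappa$ and using Lemma \ref{fewsums}, we see that
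\begin{equation}\label{countsmall}
\text{there are at most }\exp(C_bv_\Lambda(n))\text{ matrices which are $(\Lambda,b)$-small.}
\end{equation}
A product of $m$ strictly upper triangular matrices is zero. So in the expansions of $(1+X)^{-1}$ and $\prod_i(1+X_i)$, only terms of degree less than $m$ survive. It follows that the inverse of a $(\Lambda,b)$-small matrix, and any product of at most $n^b$ of them, is $(\Lambda,b')$-small, where $b'$ depends only on $b$ and $m$. We can also enlarge $\Lambda$ at the cost of increasing $b$. Below, \emph{$\Lambda$-small} means $(\Lambda,b)$-small for some $b$ that depends on $\beta$ and on our fixed choices, but not on $n$ or $g$.

Let $g\in(U\cap B(n))^{n^\beta}$. Then $g$ is given by a word of length at most $n^{\beta+1}$ in which every prefix has diagonal part in $\pi(B(n))$. Substitute \eqref{decomp} for each generator, and move all the factors $\pi(s)z_s$ to the right. Since $\pi(g)=1$, we obtain
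\[
g=x_1\cdots x_M\,z,\qquad M\le Cn^{\beta+1}.
\]
Each $x_i$ has the form $tz'y(z')^{-1}t^{-1}$ with $y\in Y$ and $t\in\pi(B(n))$. Both $z$ and $z'$ are products of at most $n^{\beta+1}$ of the $z_s$, so they are $\{1\}$-small. If $y$ has label $\chi$, give $x_i$ the same label. Then $z'y(z')^{-1}\in\bU_\chi$, and conjugation by $t$ multiplies its entries by bounded powers of $\chi(t)$. So $x_i$ lies in $\bU_\chi$ and is $\chi(G)$-small.

We now use Hall's collecting process. A \emph{shape} is a bracket $w$ with fewer than $m$ variables, each labelled by an element of $\mathcal R$. There are finitely many shapes. Let $J(w)$ be the set of labels. A \emph{letter} of shape $w$ is a value of $w$ at elements $x_i$ with matching labels. Such a letter is $\Lambda_{J(w)}$-small, and it equals $1$ unless $J(w)$ is linked.

List the shapes so that the number of variables never decreases, and treat them in turn. Suppose the unsorted part of the word has $M'$ letters, none of an earlier shape. Move the letters of the current shape to its left end, beginning with the leftmost one. We do this with the identity $yx=xy[y,x]$, and we delete brackets with $m$ or more variables. Every letter left unsorted has the form
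\[
[\dots[[y,y_1],y_2],\dots,y_j],\qquad 0\le j<m,
\]
where $y$ was an unsorted letter of a later shape and $y_1,\dots,y_j$ is a subsequence of the letters that were moved. Each such expression is produced at most once. So at most $(M'+1)^m$ letters remain unsorted, and all have later shapes.

After a bounded number of rounds we have $g=\bigl(\prod_wg_w\bigr)z$, where $g_w$ is a product of at most $n^C$ letters of shape $w$. Thus $g_w$ is $\Lambda_{J(w)}$-small, and $g_w=1$ unless $J(w)$ is linked. By \eqref{countsmall} there are at most $\exp(CV(n))$ choices for each $g_w$ and for $z$, and hence for $g$.
\end{proof}

\subsection{Passing to the Zariski closure}

The subgroups $\bU_\chi$ may meet $G$ trivially. We will show that their elements can still be used to prove richness. Let $\bN\subset\bU$ be the Zariski closure of $[G,G]$. It is normalized by $G$, so $\bN G$ is a group.

For $u\in\bU_\chi$ and $s\in K$, let $u[s]$ be the matrix obtained by multiplying each entry of weight $\chi^\mu$ by $s^\mu$. Then
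\begin{equation}\label{scale}
tut^{-1}=u[\chi(t)]\quad\text{for }t\in\bT,\qquad u[0]=1 .
\end{equation}

\begin{lemma}\label{inN}
Every $\bU_\chi$ is contained in $\bN$. For every $g\in G$ there is $c\in\bC\cap\bN G$ with $\pi(c)=\pi(g)$.
\end{lemma}
\begin{proof}
By density, $\bN$ contains all commutators of elements of $\bG$. If $u\in\bU_\chi$, then \eqref{scale} shows that $u^{-1}u[s]\in\bN$ for all $s\ne0$. As $\bN$ is closed, this also holds at $s=0$, and so $u\in\bN$. The second claim now follows from \eqref{decomp}, with $c=\pi(g)z$.
\end{proof}

\begin{lemma}\label{interp}
Every finitely generated subgroup $H$ of $\bN G$ is a quotient of a finitely generated subgroup of $G^F$, for some finite $F$.
\end{lemma}
\begin{proof}
Write the generators of $H$ as $h_i=y_ig_i$, $1\le i\le k$, with $y_i\in\bN$ and $g_i\in G$. For a word $\omega$ in the free group on $k$ letters, consider the matrix valued function
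\[
f_\omega(x_1,\dots,x_k)=\omega(x_1g_1,\dots,x_kg_k)-1,\qquad x_i\in\bN .
\]
Put $x_i=1+X_i$, so that $x_i^{-1}=\sum_{j<m}(-X_i)^j$. A product of upper triangular matrices is zero if $m$ of its factors are strictly upper triangular. So the entries of $f_\omega$ are polynomials of degree less than $m$ in the entries of the $X_i$, however long $\omega$ is.

The restrictions of all polynomials of degree less than $m$ to $\bN\times\dots\times\bN$ form a finite dimensional space. The $k$-tuples from $[G,G]$ are Zariski dense. Hence there is a finite set $\mathcal F$ of these tuples such that a function in the space which vanishes on $\mathcal F$ vanishes identically.

Let $F=|\mathcal F|$ and $\tilde h_i=(x_ig_i)_{x\in\mathcal F}\in G^F$. If $\omega(\tilde h_1,\dots,\tilde h_k)=1$, then $f_\omega$ vanishes on $\mathcal F$. It therefore vanishes at $(y_1,\dots,y_k)$, which says that $\omega(h_1,\dots,h_k)=1$. So $\tilde h_i\mapsto h_i$ defines a homomorphism onto $H$.
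\end{proof}

\subsection{Finding dissociated elements}

\begin{proposition}\label{rich}
If $J$ is linked, then $G$ is $v_{\Lambda_J}$-rich.
\end{proposition}
\begin{proof}
Take $w$, $\chi_i$ and $u_i$, $1\le i\le l$, as in Definition \ref{VG}. Using Lemma \ref{inN}, choose $c_1,\dots,c_k\in\bC\cap\bN G$ whose diagonal parts form a basis of $\pi(G)$. Let $H\subset\bN G$ be generated by the $c_j$ and the $u_i$. By Lemmas \ref{interp} and \ref{perm}, it is enough to show that $H$ is $v_{\Lambda_J}$-rich.

For $a\in\Z^k$ put $c(a)=c_1^{a(1)}\cdots c_k^{a(k)}=t(a)z(a)$, with $t(a)\in\bT$ and $z(a)\in\bU_0$. For $\ba=(a_1,\dots,a_l)\in\Z^{kl}$ define
\[
W(\ba,b)=w\bigl(c(a_1)u_1^{\,b}c(a_1)^{-1},\ c(a_2)u_2c(a_2)^{-1},\ \dots,\ c(a_l)u_lc(a_l)^{-1}\bigr).
\]
In characteristic zero $b$ ranges over $\Z$. In positive characteristic we use only $b=1$. The length of $W(\ba,b)$ in $H$ is at most $C(1+|\ba|+|b|)$, and $W(0,1)\ne1$.

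Let $\Gamma_0$ be generated by all the $W(\ba,b)$. Choose a position above the diagonal, as close to the diagonal as possible, at which some $W(\ba,b)$ is nonzero. All elements of $\Gamma_0$ vanish on the nearer superdiagonals. So the entry in this position is a homomorphism $\varphi_0:\Gamma_0\to(K,+)$. The function $\theta(\ba,b)=\varphi_0(W(\ba,b))$ is not identically zero. We first find its form.

Call a function from a lattice to $K$ \emph{polynomial} if all of its finite differences of some order vanish. In characteristic zero this is the usual notion. Sums and products of polynomial functions are polynomial. If $z$ is unitriangular, the entries of $z^j=\sum_{i<m}\binom ji(z-1)^i$ are polynomial in $j\in\Z$. So the entries of
\[
y_1=z(a_1)u_1^{\,b}z(a_1)^{-1}\qquad\text{and}\qquad y_i=z(a_i)u_iz(a_i)^{-1}\quad(i\ge2)
\]
are polynomial in $(\ba,b)$. Also $y_i\in\bU_{\chi_i}$. The chosen entry of $w(y_1[s_1],\dots,y_l[s_l])$ is a polynomial in $s_1,\dots,s_l$ and the entries of the $y_i$. It vanishes when any $s_i$ is zero, so it is divisible by $s_1\cdots s_l$. We set $s_i=\chi_i(t(a_i))$ and use \eqref{scale}. This gives a finite sum
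\[
\theta(\ba,b)=\sum_\mu\psi_\mu(\ba)P_\mu(\ba,b),\qquad
\psi_\mu(\ba)=\prod_{i=1}^l\chi_i(t(a_i))^{\mu_i},
\]
in which each $P_\mu$ is polynomial and every $\mu_i\ge1$. The $a_i$ vary independently. Therefore the image of each character $\psi_\mu$ has finite index in $\Lambda_J$.

Next we isolate one character. Let $\mathcal E$ be the space of functions of $\ba$ of the form $\sum\psi_\mu Q_\mu$, with these $\mu$ and with $Q_\mu$ polynomial. It is a sum of generalized eigenspaces for the translations, belonging to the characters $\psi_\mu$. If $0\ne f\in\mathcal E$, then the translates of $f$ span a finite dimensional space. This space contains a common eigenvector, which must be a multiple of some $\psi=\psi_\mu$. So there is a finite $K$-linear combination $D$ of translations with $Df=\psi$.

In positive characteristic we take $f=\theta(\cdot,1)$, and obtain
\[
\psi(\ba)=\sum_{j=1}^F\kappa_j\,\theta(\ba+\mathbf e_j,1)
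\]
for fixed $\kappa_j\in K$ and $\mathbf e_j\in\Z^{kl}$. Let $\Gamma=\Gamma_0^F\subset H^F$ and $\varphi(\gamma_1,\dots,\gamma_F)=\sum\kappa_j\varphi_0(\gamma_j)$. The element $(W(\ba+\mathbf e_j,1))_j$ of $\Gamma$ has image $\psi(\ba)$.

In characteristic zero, $\theta$ is a nonzero polynomial in $b$ with coefficients in $\mathcal E$, and $\theta(\ba,0)=0$. So its degree in $b$ is at least one. Taking repeated differences in $b$, we reach $bf(\ba)+f_0(\ba)$ with $0\ne f\in\mathcal E$. Applying $D$ gives
\[
b\psi(\ba)+Df_0(\ba)=\sum_{j=1}^F\kappa_j\,\theta(\ba+\mathbf e_j,b+b_j)
\]
for fixed $\kappa_j$, $\mathbf e_j$ and $b_j$. Define $\Gamma$ and $\varphi$ as before, and let $\widetilde W(\ba,b)=(W(\ba+\mathbf e_j,b+b_j))_j$. The element $\widetilde W(\ba,b)\widetilde W(\ba,0)^{-1}$ of $\Gamma$ has image $b\psi(\ba)$.

Let $\Lambda$ be the image of $\psi$, so that $v_\Lambda=v_{\Lambda_J}$. Each $\lambda\in\Lambda$ equals $\psi(\ba)$ for some $\ba$ with $|\ba|\le C|\lambda|$. Thus every element $b\lambda$ in Proposition \ref{manysums} is the image under $\varphi$ of an element of length at most $Cn$ in $H^F$. This shows that $H$ is $v_{\Lambda_J}$-rich.
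\end{proof}

\section{Large Time Heat Kernel Estimates for $X$}

\subsection{The general case}

The upper and lower bounds now match.

\begin{theorem}\label{final}
Let $G$ be an infinite, finitely generated, amenable subgroup of a finite product $\prod_i\GL_{m_i}(K_i)$, and let $X$ be a complex with underlying group $G$. Choose a subgroup $G_0$ of finite index whose projections $G_1,G_2,\dots$ are all prepared, and put $V=\max_{i\ge1}V_{G_i}$. If $V=\log n$, then $G$ is virtually nilpotent. Otherwise
\[
\sup_{x\in X}h_t(x,x)\approx p_{2\lceil t\rceil}(e,e)\approx\exp(-\Phi_V(t))
\qquad\text{and}\qquad\Fol(n)\approx\exp V(n).
\]
\end{theorem}
\begin{proof}
The projections of $G$ are amenable, so each has a prepared subgroup of finite index. We can take $G_0$ to be the intersection of the preimages of these subgroups. If $V=\log n$, then every $G_i$ with $i\ge1$ is nilpotent, and so is $G_0$.

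Otherwise $V\ge n$. By Proposition \ref{thin}, each projection is $V$-thin. By Proposition \ref{rich}, one of them is $V$-rich. The group $G_0$ lies in their product and maps onto each of them. By Lemma \ref{perm} it is both $V$-thin and $V$-rich. Propositions \ref{below} and \ref{above} give the estimates for $G_0$, and therefore for $G$. Finally, \eqref{piv} transfers the heat kernel estimate to $X$.
\end{proof}

Together with the theorems of Varopoulos and Kesten, this proves all of Theorem \ref{main} except the claim about finite presentation, which is Corollary \ref{nolog} below. Different gauges give inequivalent F\o lner functions. So $V$ does not depend on the representation or on our other choices, and it is a quasi-isometry invariant. We call it the gauge of $G$.

\subsection{Metabelian groups}

Wehrfritz \cite{Weh} proved that every finitely generated metabelian group $G$ embeds in a finite product of general linear groups over fields. So Theorem \ref{final} applies. We can state the answer without an embedding.

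Let $M=[G,G]$, and let $R$ be the ring of endomorphisms of $M$ generated by the conjugations. This is a finitely generated commutative ring, and $M$ is a faithful finitely generated $R$-module. For a prime ideal $\fp$, let $\Lambda_\fp$ be the image of $G$ in the units of $R/\fp$.

\begin{corollary}\label{metab}
Let $G$ be finitely generated and metabelian, but not virtually nilpotent. Let $\delta$ be the Krull dimension of $R$. Suppose that for every prime $\fp$ with $\dim R/\fp=\delta$, the ring $R/\fp$ has characteristic zero and $\Lambda_\fp$ has rank $\delta-1$. Then the gauge of $G$ is $n^{\delta-1}\log n$. In all other cases it is $n^\delta$. In particular, $\delta$ is a quasi-isometry invariant of such groups.
\end{corollary}
\begin{proof}
A finitely generated domain of transcendence degree $d$ has dimension $d$ in positive characteristic, and $d+1$ in characteristic zero. So if $\dim R/\fp=j$, then $v_{\Lambda_\fp}$ is $n^j$ or $n^{j-1}\log n$. It follows that $v=\max_\fp v_{\Lambda_\fp}$ is attained at a prime of dimension $\delta$, and that $v$ is the gauge named in the statement. We must show $V=v$.

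Let $G_i\subset\GL_m(K)$ be a projection of $G_0$ with $V_{G_i}=V$. Its group $\bN$ is abelian and contains each $\bU_\chi$. So linked sets have one element, and $V=v_{\chi(G_i)}$ for some $\chi$ with $\bU_\chi\ne1$. Choose $1\ne u\in\bU_\chi$, and choose a nonzero entry of $u-1$ as close to the diagonal as possible. Let its weight be $\chi^\mu$.

Suppose $\sum k_gg\in\Z[G_0]$ annihilates $M$. Letting $g$ act through its projection, we have $\prod_g(gxg^{-1})^{k_g}=1$ for all $x\in[G_i,G_i]$. By density this holds on $\bN$, and in particular at $x=u$. Reading the chosen entry gives $\sum k_g\chi(g)^\mu=0$. Thus $\chi^\mu$ defines a homomorphism to $K$ from the subring of $R$ generated by $G_0$. The ring $R$ is integral over this subring and $K$ is algebraically closed, so the homomorphism extends to $R$. If $\fp$ is its kernel, then $\chi(G_i)^\mu$ has finite index in $\Lambda_\fp$. Hence $V\le v$.

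Conversely, let $\fp$ attain $v$. Since $v\ge V\ge n$, the group $\Lambda_\fp$ is infinite. The prime $\fp$ is minimal, so it is the annihilator of some $x\in M$. The isomorphism $Rx\to R/\fp$ sends $gx^bg^{-1}$ to $b\lambda$, where $\lambda$ is the image of $g$. This element has length at most $2|g|+Cb$. By Proposition \ref{manysums}, $G$ is $v$-rich. Comparing Proposition \ref{above} with Theorem \ref{final} gives $v\le V$.
\end{proof}

\subsection{Simply connected complexes}

If $X$ is simply connected, then $G$ is finitely presented. We will use the following theorem of Bieri and Strebel \cite{BS}. Suppose a finitely presented group with no nonabelian free subgroup maps onto an extension of an abelian group $Q$ with abelian kernel $M$. Then for each nonzero homomorphism $\nu:Q\to\mathbb R$, the module $M$ is finitely generated over one of the monoid rings $\Z[\{\nu\ge0\}]$ and $\Z[\{\nu\le0\}]$.

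\begin{corollary}\label{nolog}
If the group in Theorem \ref{final} is finitely presented and not virtually nilpotent, then $V=n^d$ for some integer $d\ge1$.
\end{corollary}
\begin{proof}
Suppose $V=n^d\log n$ with $d\ge1$. Then $V$ is attained by a projection $G_i$ in characteristic zero, and we work in its closure $\bG$. The Lie algebra $\fu=\log\bU$ is the sum of its weight spaces $\fu_\alpha$. We write $\fu_0$ for the space of trivial weight. We have $\bU_\chi=\exp\bigoplus_{\mu\ge1}\fu_{\chi^\mu}$.

By the Campbell--Hausdorff formula, $\log w(e^{X_1},\dots,e^{X_l})$ is the Lie bracket of the same form as $w$, plus longer Lie brackets which each involve every $X_j$. So a nontrivial group bracket yields a nonzero Lie bracket of weight vectors with the same set of primitive characters. The converse follows by replacing $X_j$ with $s_jX_j$ and taking the coefficient of $s_1\cdots s_l$. Thus $V$ is the largest gauge of a group
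\[
\Lambda=\alpha_1(G_i)\cdots\alpha_l(G_i),
\]
where $\alpha_1,\dots,\alpha_l$ are the weights, all nontrivial, of the vectors in a nonzero Lie bracket. Choose such a bracket with $v_\Lambda=V$ and with $l$ as large as possible. Put $\alpha=\alpha_1$.

We claim that $\fu_\alpha\not\subset[\fu,\fu]$. Otherwise $\fu_\alpha=\mathfrak y+[\fu_0,\fu_\alpha]$, where $\mathfrak y$ is the sum of the $[\fu_\beta,\fu_\gamma]$ with $\beta,\gamma$ nontrivial and $\beta\gamma=\alpha$. The space $\mathfrak y$ is stable under $\fu_0$, which acts nilpotently. Iterating gives $\fu_\alpha=\mathfrak y$. Substituting for the first vector, we obtain a longer nonzero bracket whose group contains $\Lambda$. This contradicts our choice.

So there is a linear form $\xi\ne0$ on $\fu$ which vanishes on $[\fu,\fu]$ and on all weight spaces other than $\fu_\alpha$. Sending $ut$ to the map $x\mapsto\alpha(t)x+\xi(\log u)$ defines a homomorphism of $\bG$ onto the affine group of $K$. Pass to a subgroup of finite index in $G_0$ so that $Q=\alpha(G_i)$ is torsion free. The image of $G_0$ in the affine group is Zariski dense, so it is not abelian. Its translations therefore form a nonzero $\Z[Q]$-submodule $M$ of $K$.

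The rank of $\Lambda$ equals its transcendence degree. So multiplicatively independent elements of $\Lambda$ are algebraically independent. In particular this holds for a basis $x_1,\dots,x_s$ of $Q$, and $s\ge1$. By the theorem of Bieri and Strebel, after possibly inverting $x_1$, the module $M$ is finitely generated over $\Z[x_1,x_2^{\pm1},\dots,x_s^{\pm1}]$. Since $x_1^{-1}M\subset M$ and $0\ne M\subset K$, it follows that $x_1^{-1}$ is integral over this ring. That is false.
\end{proof}

Every $d\ge1$ does occur for a finitely presented group. In Example \ref{affine}, take $\Lambda\subset\Fp(x_1,\dots,x_d)^*$ generated by the $x_i$ and the $1+x_i$. The resulting group is finitely presented by Baumslag's construction \cite{Bau}, and its gauge is $n^d$.

In cases (2) and (3), our results determine $\log\sup_xh_t(x,x)$ up to a bounded factor. They do not say whether its ratio to $\Phi_V(t)$ converges. Such a limit would depend on the metric of $X$ as well as on the group.

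\begin{thebibliography}{99}\small
\bibitem{Ale} G. Alexopoulos. A lower estimate for central probabilities on polycyclic groups. \emph{Canad. J. Math.} 44, 1992.
\bibitem{Bau} G. Baumslag. Subgroups of finitely presented metabelian groups. \emph{J. Austral. Math. Soc.} 16, 1973.
\bibitem{BS} R. Bieri and R. Strebel. Valuations and finitely presented metabelian groups. \emph{Proc. London Math. Soc.} 41, 1980.
\bibitem{Borel} A. Borel. \emph{Linear Algebraic Groups}. Second edition, Springer, 1991.
\bibitem{Boyd} D. Boyd. Kronecker's theorem and Lehmer's problem for polynomials in several variables. \emph{J. Number Theory} 13, 1981.
\bibitem{BZ} J. Brieussel and T. Zheng. Speed of random walks, isoperimetry and compression of finitely generated groups. \emph{Ann. of Math.} 193, 2021.
\bibitem{CGP} B. Conrad, O. Gabber and G. Prasad. \emph{Pseudo-reductive Groups}. Second edition, Cambridge University Press, 2015.
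\bibitem{CGrP} T. Coulhon, A. Grigor'yan and C. Pittet. A geometric approach to on-diagonal heat kernel lower bounds on groups. \emph{Ann. Inst. Fourier} 51, 2001.
\bibitem{Er} A. Erschler. On isoperimetric profiles of finitely generated groups. \emph{Geom. Dedicata} 100, 2003.
\bibitem{EF} A. Erschler and J. Frisch. Poisson boundary of group extensions. arXiv:2206.11111.
\bibitem{EFR} A. Erschler, J. Frisch and M. Rychnovsky. Poisson boundary for upper-triangular groups. arXiv:2305.13231.
\bibitem{EZ} A. Erschler and T. Zheng. Isoperimetric inequalities, shapes of F\o lner sets and groups with Shalom's property $H_{\rm FD}$. \emph{Ann. Inst. Fourier} 70, 2020.
\bibitem{Jac} L. Jacoboni. Metabelian groups with large return probability. \emph{Ann. Inst. Fourier} 69, 2019.
\bibitem{Kes} H. Kesten. Full Banach mean values on countable groups. \emph{Math. Scand.} 7, 1959.
\bibitem{LSW} D. Lind, K. Schmidt and T. Ward. Mahler measure and entropy for commuting automorphisms of compact groups. \emph{Invent. Math.} 101, 1990.
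\bibitem{PS0} C. Pittet and L. Saloff-Coste. Amenable groups, isoperimetric profiles and random walks. In \emph{Geometric Group Theory Down Under}, de Gruyter, 1999.
\bibitem{PS1} C. Pittet and L. Saloff-Coste. On the stability of the behavior of random walks on groups. \emph{J. Geom. Anal.} 10, 2000.
\bibitem{PS2} C. Pittet and L. Saloff-Coste. On random walks on wreath products. \emph{Ann. Probab.} 30, 2002.
\bibitem{PS3} C. Pittet and L. Saloff-Coste. Random walks on finite rank solvable groups. \emph{J. Eur. Math. Soc.} 5, 2003.
\bibitem{Piv} M. Pivarski. \emph{Heat Kernels on Euclidean Complexes}. PhD thesis, Cornell University, 2006. arXiv:0801.3038.
\bibitem{SC} L. Saloff-Coste. Probability on groups: random walks and invariant diffusions. \emph{Notices Amer. Math. Soc.} 48, 2001.
\bibitem{SZ} L. Saloff-Coste and T. Zheng. Random walks on free solvable groups. \emph{Math. Z.} 279, 2015.
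\bibitem{Smyth} C. Smyth. A Kronecker-type theorem for complex polynomials in several variables. \emph{Canad. Math. Bull.} 24, 1981.
\bibitem{Tits} J. Tits. Free subgroups in linear groups. \emph{J. Algebra} 20, 1972.
\bibitem{VSC} N. Varopoulos, L. Saloff-Coste and T. Coulhon. \emph{Analysis and Geometry on Groups}. Cambridge University Press, 1992.
\bibitem{Weh} B. A. F. Wehrfritz. Faithful representations of finitely generated metabelian groups. \emph{Canad. J. Math.} 27, 1975.
\end{thebibliography}

\end{document}
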